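\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{obs}{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}
\newcommand{\La}{\Lambda}\newcommand{\Th}{\Theta}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\title{Positive Metric Entropy in the Driven Pendulum for All Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sinusoidally driven pendulum has a positive Lyapunov exponent on a set of initial conditions of positive area, for every length, every driving frequency and every non-zero amplitude. There is one such ergodic set at each sufficiently high resonance. The stroboscopic map is moreover universal: its rescaled iterates approximate every area-preserving map of the disc. The proof uses no computer assistance and no smallness assumption.
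\end{abstract}

\maketitle

\section{Introduction}

Rigorous proofs of chaos in a given mechanical system usually produce a horseshoe. A hyperbolic horseshoe of a smooth area-preserving map has zero area, so it says nothing about a solution picked at random. Simulations suggest something stronger, a \emph{chaotic sea}: a set of positive area on which the Lyapunov exponent is positive. By Pesin's formula this amounts to positive metric entropy. It is hard to establish because elliptic islands are scattered through the sea \cite{Du} and rule out invariant cone fields.

We treat this question for the driven pendulum
\begin{equation}\label{pend}
\ddot x=-\frac g\ell\sin x+A\sin(\omega_0t).
\end{equation}
Let $f$ be its map over one forcing period, acting on $\A=(\R/2\pi\Z)\times\R$. Using topological criteria from \cite{PT,PP} and interval arithmetic, Capi\'nski, Llavayol and Passeggi \cite{CLP} found rotational horseshoes for $(g,\ell,A,\omega_0)=(1.5,1,0.5,1)$, and for over $96.55\%$ of the $A\in[1,1.5]$ when $g=\ell=\omega_0=1$. We show that chaos occurs with positive probability, and for all parameters.

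\begin{thma}
Let $g,\ell,\omega_0>0$ and $A\ne0$. For every sufficiently large integer $n$ there is a bounded $f$-invariant set $\Sigma_n\subset\A$ of positive area such that:
\begin{enumerate}
\item $f$ is ergodic on $\Sigma_n$ and has a positive Lyapunov exponent there;
\item the solutions starting in $\Sigma_n$ have mean angular velocity $(n+o(1))\omega_0$.
\end{enumerate}
In particular $f$ has positive metric entropy. For each such $n$, a set with these properties exists for every forcing of the same period that is close enough to $A\sin(\omega_0t)$ in $L^1$.
\end{thma}

\begin{obs}
The sets $\Sigma_n$ lie at high velocity and are extremely small. We do not prove that the large sea visible in simulations at low velocity has a positive exponent.
\end{obs}

We deduce Theorem A from the following statement, which says that $f$ is \emph{universal} in the sense of Turaev \cite{Tu}.

\begin{thmb}
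Let $g,\ell,\omega_0>0$ and $A\ne0$. Every smooth embedding of the closed unit disc into $\R^2$ that preserves area and orientation is a $C^\infty$ limit of maps $Q^{-1}\circ f^k\circ Q$, where $k\ge1$ and $Q$ is an embedding of a disc with constant Jacobian.
\end{thmb}

\subsection{Physical interpretation and earlier work}

A solution in $\Sigma_n$ makes about $n$ turns per forcing period, but its deviation from uniform rotation is unpredictable. Indeed, by Pesin theory, a power of $f$ is Bernoulli on a subset of $\Sigma_n$ of positive area. Since the area is positive, a random initial condition has a non-zero chance of behaving in this way.

For the standard map at large generic parameters, Gorodetski \cite{Go} proved that the orbits with non-zero exponent have full Hausdorff dimension. Berger and Turaev \cite{BT} obtained positive metric entropy after a $C^\infty$-small perturbation near any elliptic point. Universality is known to be generic near homoclinic tangencies and elliptic points \cite{GST,GT}. These arguments perturb the system, so they do not apply to a prescribed equation. Recently the standard map was shown to have positive metric entropy at all large parameters \cite{OAI}; see also \cite{Sl}. That map acts on a torus and expands strongly on most of it. The pendulum has no such global structure, and we know of no earlier proof of positive metric entropy for \eqref{pend} at any parameter value.

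Our proof has three parts. Section \ref{s.crit} gives an open set of maps with positive entropy. Its plan, which is to combine an estimate on cancellations with approximate independence across expanding orbit segments, follows \cite{OAI}. It also uses Yomdin's reparametrizations \cite{Yo}, the limited smoothness of unstable directions (compare \cite{HK}), and a multiscale scheme in the spirit of \cite{Gou}. Section \ref{s.strat} shows that rescalings of the standard family reach this open set. It builds on \cite{Tu,GST} and on the modulus of Palis \cite{Pa}. Section \ref{s.res} finds the whole standard family inside each single pendulum. This makes rigorous a picture due to Chirikov \cite{Ch}, by Lazutkin's complex method \cite{LST,Ge}.

\section{Preliminaries}

The \emph{standard map} $S_K$ is the map $(u,v)\mapsto(u+v',v')$ of $\R^2$, where $v'=v-K\sin u$.

We call $G$ a \emph{rescaling limit} of a sequence $G_n$ if $Q_n^{-1}G_n^{k_n}Q_n\to G$ in $C^\infty_{\rm loc}$. Here $k_n\ge1$, the $Q_n$ are embeddings of discs that exhaust $\R^2$, and $\det DQ_n/\det DQ_n(0)\to1$ in $C^\infty_{\rm loc}$. Replacing the second coordinate by the integral of this quotient makes the Jacobian exactly constant.

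\begin{definition}
Fix the parameters in \eqref{pend}. Let $\cR$ be the set of diffeomorphisms of $\R^2$ that are rescaling limits of the constant sequence $G_n=f$, in such a way that the orbit segments used at stage $n$ make $n+o(1)$ turns in each forcing period.
\end{definition}

By a diagonal argument, $\cR$ contains every rescaling limit of its own elements. In particular it is closed.

We use two standard facts. First, a bounded invariant set of positive area on which the exponent is positive contains an ergodic component of positive area \cite{Pe}. Second, let $\mathrm{id}+h(X+o(1))$ be holomorphic area-preserving maps on a fixed domain, with $h\to0$, and let the field $X$ have a saddle with exponents $\pm1$. Then the maps have nearby saddles with multipliers $e^{\pm h(1+o(1))}$, and the linearizing parametrizations of their separatrices converge to those of $X$ on fixed complex discs; see \cite{FS}.

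We also need the splitting theorem for the \emph{semistandard map}.

\begin{thm}[\cite{LST,Su,Ge}]\label{t.semi}
The equation $u(s+1)-2u(s)+u(s-1)=e^{u(s)}$ has entire solutions $u^\pm$ with $u^\pm(s)=\log(2/s^2)+O(s^{-2})$ as $s\to\infty$ outside any sector around the half-axis $\R_\mp$. Take the logarithms to agree in the upper half-plane. As $s\to\infty$ in a sector around the positive imaginary axis, $w=u^+-u^-$ is $O(s^Ce^{2\pi is})$, and
\[
e^{-2\pi is}\bigl(w(s)\dot u^-(s-1)-w(s-1)\dot u^-(s)\bigr)
\]
tends to a non-zero limit, Lazutkin's constant.
\end{thm}

\section{Underlying Theoretical Results}\label{s.crit}

In this section $f$ is a general map of $\T\times\R$, where $\T=\R/\Z$. Let $\delta>0$ and let $\La$ be a large integer. For integers $a\in[\delta\La,(1-\delta)\La-1]$ put $s_a=a^3\La^{-9}$ and
\begin{gather*}
R_a(\rho)=\{(x,y):\ \La x-a\in[\rho,1-\rho],\ y\in[\rho,1-\rho]\},\\
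\phi_a(x,y)=\bigl(\La x-a,\ (y+a)/\La+s_a(\La x-a)\bigr).
\end{gather*}
These are the branches of a baker's map, slightly sheared.

\begin{thm}\label{t.crit}
There is $\delta>0$ such that for every large $\La$ there is $\sigma>0$ with the following property. Let $f$ be a smooth area-preserving diffeomorphism such that:
\begin{enumerate}
\item the derivatives of $f^{\pm1}$ of orders $1$ to $4$ are bounded by $\La^5$;
\item $\|f-\phi_a\|_{C^4(R_a(\delta))}\le\sigma$ for all $a$;
\item there is a compact invariant set $\Omega$ with $\T\times[0,1]\subset\Omega\subset\T\times[-\delta,1+\delta]$.
\end{enumerate}
Then the Lyapunov exponent is positive on at least half of $\Omega$.
\end{thm}

\begin{corollary}\label{c.open}
There are a closed disc and a composition $G_0$ of time-one maps of compactly supported Hamiltonians on $\R^2$ with the following property. Every area-preserving embedding of the disc that is $C^\infty$-close to $G_0$ has an invariant set of positive area with a positive exponent.
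\end{corollary}

\begin{proof}
Let $\chi$ be supported in $(0,1)^2$ and equal to $1$ on $[\delta/4,1-\delta/4]^2$. Put $\square=[\delta/2,1-\delta/2]^2$. Cutting off quadratic Hamiltonians by $\chi$ gives maps $U,V$ equal to $(x+y/\La,y)$ and $(x,y-x/\La)$ on $\square$. Cutting off $s_ax^2/2$ by $\chi(x,\La y-a)$ and summing over $a$ gives a map $W$ equal to $(x,y+s_ax)$ where $(x,\La y-a)\in\square$. Flow each level curve of $\sin\pi x\sin\pi y$ for a quarter of its period, with a cutoff near the boundary of the unit square. This gives a map $J$ equal to $(1-y,x)$ on $\square$. The $C^4$ norms of these four maps are bounded independently of $\La$.

Let $T(x,y)=(x+\La y,y)$ and $f_0=WVTJU$. Then $f_0=\phi_a$ on $R_a(\delta)$, the derivatives in (1) are $O(\La^4)$, and $f_0=T$ outside $\T\times(0,1)$. By Moser's theorem \cite{Mo}, exact perturbations of $f_0$ have invariant circles in $\{-\delta<y<0\}$ and in $\{1<y<1+\delta\}$. An exact perturbation given on $\T\times[-3,4]$ extends to the cylinder by cutting off a generating function, so Theorem \ref{t.crit} applies to it. Finally, embed this band in $\R^2$ by symplectic polar coordinates and cut off the Hamiltonian of $T$ outside it. Maps of the disc are automatically exact on the band.
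\end{proof}

We now prove Theorem \ref{t.crit}. Constants are chosen in the order $m,r,\delta,\La,\sigma$, where $m\in4\Z$ and $r\in\Z$ are large. Terms $o(1)$ refer to $\La\to\infty$. Write $\mu$ for normalized area on $\Omega$, and
\[
z_t=f^t(z),\qquad D_{i,j}=Df^{j-i}(z_i),\qquad P=\textstyle\bigcup_aR_a(3\delta).
\]
Note that $\mu(\Omega\setminus P)\le20\delta$.

\subsection{Mirrors}

A visit to $\Omega\setminus P$ may turn the expanded direction into the contracted one and so undo earlier growth. We show that a deep cancellation of this kind is unlikely.

Call $z\in\Omega$ an \emph{$n$-mirror} if $\|D_{0,-n}\|\ge\La^{(1-3/m)n}$ and there are $p\ge(1-3/m)n/m$ pairs $(i_l,j_l)$ of non-negative integers, called \emph{rungs}, with the following properties. We have $i_l+m\le i_{l+1}$ and $j_l+m\le j_{l+1}$, where $i_{p+1}=j_{p+1}=n$. For each rung $(i,j)$,
\[
z_t\in\textstyle\bigcup_aR_a(2\delta)\ \text{ for }t\in[-i-m,-i]\cup[j,j+m],\qquad \|D_{-i,j}\|,\ \|D_{-i-m,j+m}\|\le\La^4.
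\]

\begin{lemma}\label{l.mirror}
For $n\ge m$ the $n$-mirrors have area at most $\La^{-n/20}$.
\end{lemma}

\begin{proof}
Here $C$ denotes absolute constants. Fix the rungs, for which there are at most $4^n$ choices, and a horizontal or vertical unit segment $\gamma$. Let $E$ be the set of $\tau$ for which $\gamma(\tau)$ is an $n$-mirror with these rungs and $|(f^{-n}\gamma)'(\tau)|\ge\frac12\La^{(1-3/m)n}$. By Fubini it suffices to show $|E|\le\La^{-n/15}$. Put
\[
\Gamma_{i,j}=(z^-,z^+,T)=\bigl(f^{-i}\gamma,\ f^j\gamma,\ Df^{i+j}(f^{-i}\gamma)\bigr).
\]
Call an interval \emph{$(i,j)$-tame} if, after rescaling it to unit length, the first three derivatives of $z^-,z^+,T$ are bounded by $1$. Thus $[0,1]$ is $(0,0)$-tame. If $\|T\|\le\La^4$ somewhere on an $(i,j)$-tame interval, the chain rule splits it into $\La^{C(k+k'+1)}$ intervals that are $(i+k,j+k')$-tame.

\emph{Claim.} If $(i,j)$ is a rung, the part of $E$ in an $(i,j)$-tame interval is covered by $\La^{11m/12+C}$ intervals that are $(i+m,j+m)$-tame.

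Alternating these two steps covers $E$ by $\La^{11n/12+Cn/m}$ intervals that are $(n,n)$-tame. Each meets $E$ in measure at most $2\La^{-(1-3/m)n}$. For large $m$ the lemma follows.

To prove the claim, rescale the interval to $[0,1]$, cut it into $\La^{3m/4}$ equal pieces, and fix a piece $J$. On $J$ the curves $z^\pm$ are affine up to $O(\La^{-3m/2})$. Each $\tau\in E\cap J$ determines words $\mathbf a,\mathbf b$ by $f^{-l}z^-\in R_{a_l}(2\delta)$ and $f^{l-1}z^+\in R_{b_l}(2\delta)$ for $1\le l\le m$. Put $\phi^-=\phi_{a_1}\cdots\phi_{a_m}$ and $\phi^+=\phi_{b_m}\cdots\phi_{b_1}$. As $\sigma$ is chosen last, $m$ steps of $f^{\pm1}$ along these rectangles are as $C^4$-close to the affine ones as we wish. In particular $\hat T=D\phi^+\,T\,D\phi^-$ has norm at most $2\La^4$.

\emph{Counting $\mathbf a$.} We have $\hat T_{11}=\La^{2m}(T_{11}+\varsigma T_{12})$ with $\varsigma=\sum_l\La^{2-2l}s_{a_l}$. Since $\det T=1$, this forces $|T_{12}|\ge\La^{-5}$ on $J$. So the quadratic Taylor polynomial $\omega$ of $-T_{11}/T_{12}$ on $J$ satisfies $|\omega(\tau)-\varsigma|\le\La^{C-2m}$.

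Given $a_1,\dots,a_{l-1}$, let $y_l(\tau)$ be the ordinate of $\phi_{a_{l-1}}^{-1}\cdots\phi_{a_1}^{-1}$ applied to the affine approximation of $z^-$. Let $\omega_l=\La^{2l+4}(\omega-\sum_{k<l}\La^{2-2k}s_{a_k})$. For $l\le m-C$,
\[
|y_l-a_l/\La|\le2/\La,\qquad|\omega_l-(a_l/\La)^3|\le1/\La .
\]
If $l\le3m/4$, then $y_l$ varies by $O(1/\La)$ over $J$, so $a_l$ takes at most $C$ values. In general, either $y_l$ is constant or $\omega_l$ is a quadratic polynomial $\Pi(y_l)$. In the second case $|y_l^3-\Pi(y_l)|\le8/\La$ puts $y_l$ within $2\La^{-1/3}$ of one of three roots. So $a_l$ takes at most $C\La^{2/3}$ values. Altogether there are at most $\La^{m/6+C}$ words $\mathbf a$.

\emph{Counting $\mathbf b$.} Let $\tau_1,\tau_2$ have the same $\mathbf a$, and let $\Delta$ denote differences between them. Then $\Delta z^-=D\phi^-v$ with $|v|\le2$. Since $(z^+)'=T(z^-)'$, we have $\Delta z^+=T(\tau_1)\Delta z^-+O(\La^{-3m/2})$. Hence $D\phi^+\Delta z^+=O(\La^4)$, and the abscissa of $\Delta z^+$ is $O(\La^{4-m})$. The word $\mathbf b$ consists of the first $m$ digits of the abscissa of $z^+$ in base $\La$. So it takes $O(\La^4)$ values for each $\mathbf a$.

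\emph{Taming.} Fix both words and take the convex hull of the corresponding parameters. The rectangles are convex and $z^\pm$ are nearly affine, so on this hull the orbits stay in the prescribed rectangles with margin $\delta$. After rescaling $J$ to unit length, the third derivative of $\Gamma_{i+m,j+m}$ is at most $C\La^{2m-9m/4}+1$. So $\Gamma_{i+m,j+m}$ is a quadratic polynomial curve $q$ up to $O(1)$ in $C^3$. On $E$ its Euclidean norm satisfies $|q|\le C\La^4$, and this inequality defines at most two intervals. By Markov's inequality each of them splits into $\La^5$ tame intervals. The total count is $\La^{3m/4+m/6+C}$.
\end{proof}

\subsection{Marked times}

Let $\mathcal H=\{|v_2|\le|v_1|/10\}$ and $\mathcal V=\{|v_1|\le|v_2|/10\}$. Call $B\in SL_2(\R)$ \emph{straight} if $B(\R^2\setminus\mathcal V)\subset\mathcal H$. The other entries of such a matrix are at most $[B]/9$ in modulus, where $[B]=|B_{11}|>2.5$. Products of straight matrices are straight, and $[BB']\ge0.99[B][B']$. On $P$ the matrix $Df$ is straight and $[Df]=\La(1+o(1))$.

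A set of times $F$ is \emph{straight for $z$} if $z_j\in P$ for $j\in F$ and $D_{i,j}$ is straight for all $i<j$ in $F$. If $i<j$ are in $F$ and $b$ times of $[i,j]$ are not in $F$, then
\begin{equation}\label{growth}
(1-o(1))(j-i-2b)\le\log_\La[D_{i,j}]\le(1+o(1))(j-i)+5b .
\end{equation}

Let $n_k=r^{5k}$. A \emph{$k$-block} is a set of times $[in_k,(i+1)n_k)$ with $i\in\Z$. For a block $I$, let $3I$ be its union with its two neighbours. For $k\ge1$, let $X_k$ be the union of the grid squares of side $\La^{-n_k}$ that consist of $r^2n_{k-1}$-mirrors.

We define \emph{bad} blocks and sets $M_k$ of \emph{marked} times recursively, starting from $M_{-1}=\emptyset$. The $0$-block $\{t\}$ is bad if $z_t\notin P$. The set $M_k$ consists of the times within distance $r^3n_j$ of a bad $j$-block for some $j\le k$. For $k\ge1$, a $k$-block $I$ is bad if one of the following holds:
\begin{enumerate}
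\item[(B1)] $3I$ contains two bad $(k-1)$-blocks whose indices differ by at least $6$;
\item[(B2)] $|I\cap M_{k-1}|>n_k/r$;
\item[(B3)] $z_t\in X_k$ for some $t\in I$.
\end{enumerate}
All other blocks are \emph{good}. A $k$-block is \emph{heavy} if it is bad or $|I\cap M_{k-1}|>n_k/2r$. Under (B2) there is a bad $(k-1)$-block within $r^3n_{k-1}$ of $I$. Otherwise $I\cap M_{k-1}=I\cap M_{k-2}$, and this set has density at most $1/r$ in each sub-block.

\begin{lemma}\label{l.straight}
If an interval $J$ meets only good $k$-blocks, then $J\setminus M_{k-1}$ is straight.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Let $k\ge1$ and let $s<t$ be consecutive elements of $J\setminus M_{k-1}$. It suffices to show that $D_{s,t}$ is straight. By induction we may assume that $[s,t]$ meets a bad $(k-1)$-block. As (B2) fails, $[s,t]$ lies in two adjacent $k$-blocks. As (B1) fails, the bad $(k-1)$-blocks meeting $[s,t]$ lie among six consecutive ones.

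Put $n=r^2n_{k-1}$ and call a time \emph{free} if it is not in $M_{k-2}$. There are free times $c<d$ with $d-c\le8n_{k-1}$ such that the two \emph{legs} $[s,c]$ and $[d,t]$ meet only good $(k-1)$-blocks. The legs have length at least $(r-1)n$. The free times in each leg form a straight set, which has density at least $1-2/r$ on every subinterval of length at least $n$. Choose $s'\in[s,s+n]$ and $t'\in[t-n,t]$ with $s',s'+1,t'-1,t'$ free. It suffices to show that $D_{s',t'}$ is straight.

For free $i\in[s',c]$ let $P_i$ have columns parallel to $D_{s',i}e_1$ and $D_{c,i}e_2$. For free $j\in[d,t']$ let $P_j$ have columns parallel to $D_{d,j}e_1$ and $D_{t',j}e_2$. Normalize the $(1,1)$ entries and the determinants to be $1$. Then $\|P_i^{\pm1}\|,\|P_j^{\pm1}\|\le2$. In these frames $D_{i,c}=\mathrm{diag}(\alpha_i,1/\alpha_i)$ and $D_{d,j}=\mathrm{diag}(\beta_j,1/\beta_j)$, so
\[
P_j^{-1}D_{i,j}P_i=\begin{pmatrix}\alpha_i\beta_jS_{11}&\beta_jS_{12}/\alpha_i\\ \alpha_iS_{21}/\beta_j&S_{22}/(\alpha_i\beta_j)\end{pmatrix},\qquad S=P_d^{-1}D_{c,d}P_c,\quad\|S\|\le\La^{n/r}.
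\]
The moduli $|\alpha_i|$ and $|\beta_j|$ increase away from $[c,d]$ and obey \eqref{growth}.

Suppose $|S_{11}|\ge\La^{-12n}$. Since $|\alpha_{s'}|,|\beta_{t'}|\ge\La^{rn/4}$, at $(i,j)=(s',t')$ the other entries are $o(1)$ times the first. Also $P_{s'}$ and $P_{t'}$ are $\mathrm{id}+o(1)$, by the choice of $s',t'$. Hence $D_{s',t'}$ is straight.

Suppose instead $|S_{11}|<\La^{-12n}$. We show that $z_c\in X_k$, which contradicts the failure of (B3). Now $|S_{12}S_{21}|\in[\frac12,\frac32]$, and the first entry is at most $1$ for $i,j\in[c-n,c+n]$. Put $\lambda_i^-=\log_\La|\alpha_i|$ and $\lambda^+_j=\log_\La|\beta_jS_{12}|$. Then $\|D_{i,j}\|\le\La^3$ whenever $|\lambda_j^+-\lambda_i^-|\le2$ and $\lambda_i^-\ge n/r$.

Consider the $j$ for which $[j,j+m]\subset[d,c+n]$ is entirely free. The intervals $[\lambda^+_j,\lambda^+_{j+1})$ are disjoint and have length $1+o(1)$. By \eqref{growth} they cover $[0,n]$ up to measure $Cmn/r$, with $C$ absolute. The same holds on the left leg. So we can choose greedily at least $(1-3/m)n/m$ points of $[2n/r,n]$ that are covered on both sides and are at least $m+2$ apart. The corresponding pairs $(c-i,j-c)$ are rungs for $z_c$. Moreover \eqref{growth} gives $\|D_{c,c-n}\|\ge\La^{(1-2/m)n}$. All these conditions hold with room to spare and $n_k=r^3n$, so they persist on the grid square of $z_c$.
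\end{proof}

\subsection{Independence}

\begin{lemma}\label{l.leaf}
Let $F\subset[0,N]$ be straight for $z$ and contain $0$ and $N$. Suppose $|[0,j]\setminus F|\le j/1000$ for all $j\le N$. Then the level curve of $X=x\circ f^N$ through $z$ contains a graph over $y\in[2\delta,1-2\delta]$, lying in the unit square, with slope at most $1/8$. Along it $|\partial_xX|$ varies by a factor at most $1.03$, and its image under $f^N$ has length at most $2\La^{-0.99N}$. The same holds for $f^{-1}$ with $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
Put $J=[D_{0,N}]$. We have $\|D_{i,j}\|\le\La^{j-i+j/100}$. Splitting at the last time of $F$ up to $i$ and using \eqref{growth} gives $\|D_{i,N}\|\le\La^{-0.99i}J$ for $i\ge1$. For $j<20$ we have $z_j\in R_{a_j}(3\delta)$ for some $a_j$.

Move a point $z'$ along the level curve for as long as $|z'_j-z_j|\le\La^{-j/2}$ for $j\ge1$ and $z'_j\in R_{a_j}(\delta)$ for $j<20$. Then $e_j=\|Df(z_j')-Df(z_j)\|$ is $O(\sigma)$ for $j<20$ and at most $\La^{5-j/2}$ afterwards. Expanding the product in these errors gives
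\[
\|D'_{i,N}-D_{i,N}\|\le J\La^{-i}\Bigl(\prod_j(1+e_j\La^{j/50})-1\Bigr)=o(1)J\La^{-i}.
\]
The case $i=0$ gives the bounds on the slope and on $\partial_xX$. The tangent vector $(dx/dy,1)$ is carried at time $j$ to $(D'_{j,N})^{-1}e_2/(D'_{0,N})_{11}$. So $|z'_j-z_j|\le2\La^{-0.99j}$, which improves the first condition. The point $z_j'$ cannot reach the boundary of $R_{a_j}(\delta)$ while $y(z')\in[2\delta,1-2\delta]$, because $\La x(z'_j)-a_j$ is within $\sigma$ of $x(z'_{j+1})$. So the curve extends as claimed. The backward proof is the same.
\end{proof}

From now on $C$ may depend on $r$. Put $\eta_0=\La^{-1}$ and $\eta_k=\La^{-n_{k-1}}$ for $k\ge1$. By Lemma \ref{l.mirror}, (B3) has probability at most $\eta_k$.

\begin{lemma}\label{l.ind}
Let $I_0,\dots,I_{L+1}$ be consecutive $k$-blocks with $L\ge r$. Let $E^-$ be an event that depends only on which of $I_0,I_1$ are bad or heavy, and let $E^+$ be such an event for $I_L,I_{L+1}$. Then
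\[
\mu(E^-\cap E^+\cap\{I_1,\dots,I_L\text{ good}\})\le C(\mu(E^-)+\eta_k)(\mu(E^+)+\eta_k).
\]
\end{lemma}

\begin{proof}
Consider triples $(N^-,t,N^+)$ with $N^-\in I_1$, $N^+\in I_L$ and $t$ in the middle third of the string. Suppose $I_1,\dots,I_L$ are good. By Lemma \ref{l.straight} and the maximal inequality, for at least $1/8$ of the triples Lemma \ref{l.leaf} applies at $z_t$, both forward to $N^+$ and backward to $N^-$. So we may fix the triple. Let $V$ be the set of points $z_t$ so obtained from the event on the left.

Let $V^s$ and $V^u$ be the unions of the vertical and of the horizontal graphs through $V$. Graphs of one family are equal or disjoint, and graphs of different families cross at most once. Label each graph by its crossing with the midline $y=\frac12$ or $x=\frac12$, and let $l^s,l^u$ be the measures of the two sets of labels. The distortion bound shows that the holonomies have derivatives in $[\frac12,2]$. Hence $\mu(V)\le Cl^sl^u\le C\mu(V^s)\mu(V^u)$.

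The event $E^+$ is determined by which of the sets $P,X_1,\dots,X_k$ contain $z_j$, for $|j-N^+|\le4n_k$. At these times the orbits of the points of one vertical graph are $\La^{-3n_k}$-close, since $N^+-t\ge rn_k/4$. The boundaries of these sets have total length at most $C(k+1)\La^{n_k}$. So the orbits that come $\La^{-3n_k}$-close to them in this window have measure at most $\eta_k$. Therefore $\mu(V^s)\le\mu(E^+)+\eta_k$, and likewise for $V^u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.crit}]
The sequence of $k$-blocks is stationary. We use the following quantities.
\begin{itemize}
\item $m_k$ is the expected density of $M_k$. A block is heavy with probability at most $2rm_k$.
\item $h_k(l)$ is the probability that $l$ consecutive $k$-blocks are bad.
\item $b_k=h_k(1)-h_k(2)$ is the probability that a bad block is followed by a good one, or the reverse.
\item $\beta_k=h_k(7)-h_k(8)$ is the probability that seven bad blocks are followed by a good one.
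\item $\gamma_k$ is the probability that a given bad block is followed, or preceded, by $L$ good blocks and then a heavy one, for some $L\in[r,20r^{10}]$.
\item $g_k$ is the probability of a \emph{gap}: in a given window of nine $(k+1)$-blocks, some good $k$-block lies between two bad ones.
\end{itemize}
We claim that
\begin{align}
\gamma_k&\le C(b_k+\eta_k)(m_k+\eta_k),\label{a1}\\
m_k&\le m_{k-1}+C(b_{k-1}+\eta_k),\label{a2}\\
g_k&\le C(\gamma_{k-1}+\eta_k),\label{a3}\\
\beta_k&\le h_k(7)-h_{k+1}(7)+g_k+C\eta_{k+1},\label{a4}\\
b_{k+1}&\le C(\beta_k+\gamma_k+\eta_{k+1})+g_k.\label{a5}
\end{align}
Inequality \eqref{a1} is Lemma \ref{l.ind}. In the others the terms $\eta$ let us disregard (B3).

For \eqref{a2}, a newly marked time lies in a good $(k-1)$-block and is within $Cn_k$ of a bad one.

For \eqref{a3}, let $J$ be a good $k$-block between two bad ones. Each of the two produces a bad $(k-1)$-block on its own side of the middle third of $J$. This is clear under (B2). Under (B1) it holds because the two witnesses cannot both lie in $J$. The middle third of $J$ contains $r$ consecutive good $(k-1)$-blocks. The maximal good string containing them gives an event counted by $\gamma_{k-1}$.

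For \eqref{a4}, take seven consecutive bad $(k+1)$-blocks. There are bad $k$-blocks in the triples of the first and of the last. So, if there is no gap, all $k$-blocks in the middle one are bad. Thus $h_{k+1}(7)\le h_k(8)+g_k+C\eta_{k+1}$.

For \eqref{a5}, let a bad $(k+1)$-block $I$ be followed by a good one, with no gap. The bad $k$-blocks in $3I$ form one non-empty string. If it has at least seven blocks, it ends inside $3I$, which is counted by $\beta_k$. Otherwise (B2) holds. Discard the $k$-blocks within $r^3+r+1$ blocks of the string. The rest of $I$ still has more than $n_{k+1}/2r$ times in $M_{k-1}$, so it contains a heavy $k$-block. This is counted by $\gamma_k$.

Put $\delta'=\delta+1/\La$ and $B_k=b_0+\dots+b_k$. The quantities $m_0,b_0,g_0,h_0(7)$ and $\sum\eta_k$ are $O(\delta')$. By \eqref{a2}, $m_k\le C(\delta'+B_k)$. Now sum the other inequalities over $k$. Since \eqref{a4} telescopes,
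\[
B_{k+1}\le C_1\delta'+C_1(\delta'+B_k)^2 .
\]
For small $\delta'$, induction gives $B_k\le2C_1\delta'$. So $m_k\le C\delta'$ for all $k$, and the block $[0,n_k)$ is good with probability at least $\frac12$. In that case Lemma \ref{l.straight} and \eqref{growth} give $\|Df^{n_k}\|\ge\La^{n_k/2}$. As $\frac1n\log\|Df^n\|$ converges almost everywhere, the theorem follows.
\end{proof}

\section{Strategy}\label{s.strat}

We return to the pendulum. By Corollary \ref{c.open} we need $G_0\in\cR$. This section reduces that to the standard family.

\begin{thm}\label{t.univ}
If $S_K\in\cR$ for all $K>0$, then $\cR$ contains every composition of time-one maps of compactly supported Hamiltonians.
\end{thm}

The idea is that a family with several independent tangencies has rescaling limits with more parameters than there are tangencies, and that this gain can be repeated.

A \emph{chain} is a second-order recurrence with periodic coefficients, identified with its map over one period. For $P\ge1$ let $\cF_P$ be the family of chains
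\[
x_i^2=1+p_ix_{i+1}+q_ix_{i-1},\qquad p_{1-i}=q_i,
\]
with positive coefficients of period $2P$. Its $2P$ parameters form a vector $\nu$. The \emph{H\'enon line} is given by $p_i=q_i=p$. We write $\cF_0$ for this line inside $\cF_1$, and read $2P$ as $2$ when $P=0$.

The map $S_K$ is the chain $u_{i+1}-2u_i+u_{i-1}=-K\sin u_i$. Substitute
\[
u_i=(-1)^i\bigl(\tfrac\pi2+2\pi j-2(1+x_i/p)/K\bigr),\qquad K=2\pi+8\pi j+(2p^{-2}-6)/K,
\]
and let $j\to\infty$. This gives $\cF_0\subset\cR$.

\subsection{Legs and folds}

A \emph{word} is a finite or infinite sequence of signs $s_i$ in which every site has a neighbour with sign $+$. Let $\nu$ lie in a thin connected neighbourhood $V$ of the segment $0<p\le0.45$ of the H\'enon line. We take $V$ to contain all small positive $\nu$. For any word and any boundary values in $[-1.55,1.55]$, the map
\[
x_i\mapsto s_i\sqrt{1+p_ix_{i+1}+q_ix_{i-1}}
\]
is a contraction of $\{0.8\le s_ix_i\le1.55\}$ with factor $0.6$. Its fixed point is holomorphic in $\nu$ and in the boundary values, on complex neighbourhoods that do not depend on the word. The effect of changing the word or a boundary value decays exponentially with distance.

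For a word on the sites $1,\dots,L$, solving the linearized recurrence gives
\begin{equation}\label{coupling}
\frac{\partial x_1}{\partial x_{L+1}}=\prod_{i=1}^Lr_i,\qquad r_i=\frac{p_i}{2x_i-q_ir_{i-1}},\quad r_0=0,\qquad
\frac{\partial x_L}{\partial x_0}=\prod_{i=1}^L\frac{q_ir_i}{p_i}.
\end{equation}
Here $r_i$ has sign $s_i$ and $|r_i|\le1/3$. For a periodic word $w$ let $L_w=-\sum\log|r_i|$, summed over a period. Lengthening a long block of $w$ by one period multiplies $\prod r_i$ by $\pm e^{-L_w}$, up to an exponentially small relative error.

We use periodic words of period $12\max(P,1)$. The word $w_0$ has only signs $+$. For $1\le j\le\max(P,1)$ the word $w_j$ has a single sign $-$, at site $j$. For $P\ge1$ the word $w_{P+1}$ has signs $-$ at the sites $0$ and $1$. Put $L_j=L_{w_j}$ and $\theta_j=L_j/L_0$.

\begin{lemma}\label{l.rank}
The differentials of $\theta_1,\dots,\theta_{P+1}$ are independent outside a proper analytic subset of $V$.
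\end{lemma}

\begin{proof}
It suffices to check this for small $\nu$. Put $f_i=p_{i-1}+q_{i+1}$, and expand $\sum\log|2x_i-q_ir_{i-1}|$ to second order in $\nu$. The coefficient of $s_i$ is $f_i/2$ to leading order. The coefficient of $s_is_{i+1}$ is $(f_ip_i+f_{i+1}q_{i+1}-p_iq_{i+1})/4$. By symmetry $p_0=q_1$ and $f_0=f_1$. Hence
\[
L_0-L_j=f_j+O(|\nu|^2)\quad(j\le\max(P,1)),\qquad L_{P+1}-2L_1+L_0=2f_1q_1-q_1^2+O(|\nu|^3),
\]
where the second formula is for $P\ge1$. The functions $f_1,\dots,f_P$ involve disjoint pairs of parameters, and $f_1=q_1+q_2$. So the $P+1$ leading terms have independent differentials. Dividing by $L_0$ does not affect this. Indeed, in logarithmic coordinates $d\log L_0\to0$ as $\nu\to0$ along a ray.
\end{proof}

Now leave the value $x_0\in[-\frac12,\frac12]$ free. Let $T$ be a pair of words, one on $i\ge1$ and one on $i\le-1$. Define
\[
\Phi_T(x_0;\nu)=x_0^2-1-p_0x_1-q_0x_{-1},\qquad\Delta_T(\nu)=\min_{x_0}\Phi_T .
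\]
A zero of $\Delta_T$ is a tangency.

Let $T_0$ have signs $-$ exactly at $\pm1$. On the H\'enon line $\Phi_{T_0}=x_0^2-1+2p|x_1|$. Differentiating the recurrence gives $|\partial_{x_0}x_1|\le\frac13$, $|\partial_{x_0}^2x_1|\le\frac13$ and $|\partial_px_i|\le4.5$. So $\Phi_{T_0}''\ge1.7$ and the minimum is interior. From $x_1^2=1+p(x_0+x_2)$ and $x_2\ge0.8$ we get $|x_1|\ge1$ and $\partial_p|x_1|\ge-1.1$, so $\partial_p\Phi_{T_0}\ge1$. For small $p$ we have $\Delta_{T_0}<0$. At $p=0.45$,
\[
\Phi_{T_0}\ge x_0^2-1+0.9\sqrt{1.36+0.45x_0}>0.
\]
Hence $\Delta_{T_0}$ has a simple zero $\nu_1$ on the H\'enon line. All pairs below agree with $T_0$ on a long stretch around $0$.

\begin{lemma}\label{l.tang}
Let $\epsilon>0$. There are $\nu_0\in V$ and pairs $T_1,\dots,T_{P+1}$ such that the $\Delta_{T_j}$ vanish at $\nu_0$ with independent differentials. Moreover $0<|mL_0-m'L_1|<\epsilon$ at $\nu_0$ for some integers $m,m'$.
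\end{lemma}

\begin{proof}
Suppose that one side of a pair $T$ ends with the periodic word $w$. Keep $k$ periods of $w$, flip one sign that follows two signs $+$, and continue with any fixed word. By \eqref{coupling} this changes $\Delta_T$ by $c(\nu)e^{-kL_w}$, where $\log|c|$ is bounded in $C^1$ uniformly in $k$. If $w\ne w_0$, both signs of $c$ are available. Indeed, we may flip either of the last two signs of a block $+++-$.

Applied to $T_0$, this gives infinitely many disjoint hypersurfaces $\{\Delta_T=0\}$ that accumulate at $\nu_1$. They cannot all lie in a proper analytic subset. Choose $(m,m')\ne0$ with $|mL_0-m'L_1|<\epsilon$ at $\nu_1$. We get a point $\nu_*$ on one of the hypersurfaces at which $0<|mL_0-m'L_1|<\epsilon$ and the conclusion of Lemma \ref{l.rank} holds. Choose $P$ of the functions $\theta_j$ whose differentials are independent on this hypersurface at $\nu_*$. Denote them by $\theta^1,\dots,\theta^P$ and their words by $w^1,\dots,w^P$. A further distant change gives a pair $T_1$ with left tail $w_0$ and right tail $w^1$.

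Suppose $T_1,\dots,T_j$ are found, with $j\le P$, and that $T_j$ has tails $w_0$ and $w^j$. Suppose also that their common zero set $\mathcal M_j$ passes near $\nu_*$, with tangent space close to the common kernel of $d\Delta_{T_1},d\theta^1,\dots,d\theta^{j-1}$. Change the two sides of $T_j$ after $k$ and $k'$ periods, with contributions of opposite signs. Let the resulting pair $T_{j+1}$ have tails $w_0$ and $w^{j+1}$, the latter being arbitrary if $j=P$. On $\mathcal M_j$,
\[
\Delta_{T_{j+1}}=c\,e^{-kL_0}-c'e^{-k'L_{w^j}},\qquad c,c'>0.
\]
This vanishes exactly where $\theta^j=k/k'+O(1/k')$, with the error measured in $C^1$. As $d\theta^j\ne0$ on $\mathcal M_j$, suitable large $k,k'$ give a regular zero as near to the given point as we wish. The differential there is nearly proportional to $d\theta^j$, so the induction continues.
\end{proof}

\begin{lemma}\label{l.cycle}
If $\cF_P\subset\cR$, then $\cF_{P+1}\subset\cR$. Moreover $\cR$ then contains every chain of period $P+1$ of the form
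\begin{equation}\label{chain}
y_j^2=\mu_j+\alpha_jy_{j+1}+\alpha_{j-1}y_{j-1},\qquad\mu_j\in\R,\ \alpha_j\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Take the data of Lemma \ref{l.tang}, with indices $j$ modulo $P+1$. Place \emph{fold sites} at multiples of $2P$ and join consecutive ones by words, called legs. Leg $j$ begins with $n$ signs of the right word of $T_j$ and ends with $n$ signs of the left word of $T_{j+1}$. In between it has long blocks of $w_0$ and of $w_1$, each of length comparable to $n$.

Let $u_j$ be the value at the $j$-th fold site. Solving on the legs reduces the recurrence to equations $\Phi_j(u_{j-1},u_j,u_{j+1};\nu)=0$. As $n\to\infty$, $\Phi_j$ tends to $\Phi_{T_j}(u_j;\nu)$ exponentially fast on a fixed complex neighbourhood. By \eqref{coupling},
\[
a_j:=-\partial\Phi_j/\partial u_{j+1}=-\partial\Phi_{j+1}/\partial u_j .
\]
The derivatives of $\log|a_j|$ are $O(1)$ in $u$ and $O(n)$ in $\nu$.

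Adding a period of $w_1$ reverses the sign of $a_j$. Adding $2m$ periods of $w_0$ and removing $2m'$ periods of $w_1$ changes $\log|a_j|$ by a non-zero amount less than $2\epsilon$. So we can choose the block lengths and $a\to0$ such that, along a subsequence, the ratios $a_j/a$ tend to limits $\hat\alpha_j$ with prescribed signs and with moduli prescribed up to a factor $e^{2\epsilon}$.

By the inverse function theorem there are $c_j$ and $\nu$ with
\[
\partial_{u_j}\Phi_j(c;\nu)=0,\qquad\Phi_j(c;\nu)=-a^2\hat\mu_j ,
\]
for any prescribed $\hat\mu_j$. They are exponentially close to the minimum points and to $\nu_0$, so the limits $\hat\alpha_j$ are unchanged. Put $u_j=c_j+ay_j$. Then
\[
a^{-2}\Phi_j\to\kappa_jy_j^2-\hat\mu_j-\hat\alpha_jy_{j+1}-\hat\alpha_{j-1}y_{j-1},\qquad\kappa_j=\tfrac12\Phi_{T_j}''>0,
\]
locally uniformly in complex $y$. The pair $(y_0,y_1)$ is a chart whose Jacobian is proportional to $a_0$, hence asymptotically constant. So the limiting chain is a rescaling limit. Scaling each $y_j$ makes $\kappa_j=1$. Letting $\epsilon\to0$ gives \eqref{chain}.

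For the first assertion use the symmetry $i\mapsto1-i$. Take the folds $T_1,\dots,T_{P+1}$ followed by their mirror images, and join the two halves by two palindromic legs. The mirrored equations repeat the original ones, so the same $P+1$ conditions on $\nu$ suffice. We obtain \eqref{chain} with period $2(P+1)$ and with arbitrary positive coefficients subject to $\mu_{1-j}=\mu_j$ and $\alpha_{-j}=\alpha_j$. The substitution $y_j=\sqrt{\mu_j}\,x_j$ gives $p_j=\alpha_j\sqrt{\mu_{j+1}}/\mu_j$ and $q_j=\alpha_{j-1}\sqrt{\mu_{j-1}}/\mu_j$. Every member of $\cF_{P+1}$ arises in this way: the ratios $p_j/q_{j+1}$ determine the $\mu_j$ up to scale, and then the $\alpha_j$ are determined.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.univ}]
By induction $\cR$ contains the chains \eqref{chain} of every period. A periodic chain $x_{i+1}+x_{i-1}=\kappa_i(x_i-m_i)^2+c_i$ takes this form under $x_i=m_i+\kappa_i^{-1/3}y_i$. So $\cR$ contains the closure $\mathcal G$ of the semigroup generated by the maps $(u,v)\mapsto(v,\psi(v)-u)$ with $\deg\psi\le2$.

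We now argue as in \cite{Tu}. For $\psi=0$ the map is a quarter turn. So $\mathcal G$ contains all horizontal and vertical shears of degree at most two. Hence it contains the affine area-preserving maps and the flows of cubes of linear forms. These Hamiltonians generate all polynomials under the Poisson bracket, because the homogeneous polynomials of each degree form an irreducible $SL_2$-module and $\{u^d,v^3\}\ne0$ has degree $d+1$. By the product formulas for sums and brackets, $\mathcal G$ approximates the flow of any polynomial Hamiltonian on compact sets where that flow is defined. Polynomial approximation of the Hamiltonian finishes the proof.
\end{proof}

\section{High Resonances}\label{s.res}

\begin{thm}\label{t.std}
For all $g,\ell,\omega_0>0$ and $A\ne0$, we have $S_K\in\cR$ for every $K>0$.
\end{thm}

Rescale time so that \eqref{pend} reads $\ddot x=-\beta\sin x+a\sin t$. By the symmetry $x\mapsto-x$ we may assume $a>0$. Put $x=\varphi(t)+\theta$ with $\varphi(t)=nt-a\sin t$. Then
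\begin{equation}\label{theta}
\ddot\theta=-\beta\sin(\theta+\varphi(t)).
\end{equation}
All limits in this section are as $n\to\infty$. Let $h^2=4\pi^2\beta J_n(a)$, where $J_n$ is the Bessel function. Since $J_n(a)\sim(a/2)^n/n!$, the number $h$ is positive and smaller than any power of $1/n$.

\subsection{Normal form}

\begin{prop}\label{p.nf}
There are holomorphic coordinates $(\Th,I)$, with $\Th$ taken modulo $2\pi$ and with constant Jacobian, in which the period map $F$ has the following form. For each fixed $R$,
\[
I'=I+h^2\sin\Th+o(\varrho^2),\qquad\Th'=\Th+I'+o(\varrho),\qquad\varrho:=he^{|\im\Th|/2},
\]
uniformly on $\{\im\Th\le R,\ \varrho\le R,\ |I|\le R\varrho\}$. In the variables $(\Th,I/h)$, an affine change that tends to the identity turns them into real coordinates. They describe an annulus of solutions that make $n+o(1)$ turns per period.
\end{prop}

\begin{proof}
Let $t_*=i\tau_*$, where $\cosh\tau_*=n/a$. Then $\varphi'(t_*)=0$ and $\varphi(t_*)=iY$, with $Y=n\tau_*-\sqrt{n^2-a^2}$. Also $\tau_*\sim\log n$ and $J_n(a)\asymp n^{-1/2}e^{-Y}$. Constants may depend on $R$.

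\emph{Step 1: coordinates.} On the segment $t=-\pi+i\tau$, $|\tau|\le\tau_*$, we seek solutions of the form
\[
\theta=\Th+It+U(\Th+It+\varphi(t),\tau).
\]
Here $U(\xi,\tau)$ is $2\pi$-periodic in $\xi$ and depends on $I$, with $|I|\le R$. Equation \eqref{theta} becomes
\[
\mathcal D^2U=-\beta\sin(\xi+U),\qquad\mathcal D=-i\partial_\tau+(I+n+a\cosh\tau)\partial_\xi .
\]
Use the norm $\sum_ke^{R|k|}\sup_\tau|U_k|$ on Fourier series in $\xi$. Invert $\mathcal D$ on the mode $k$ by integrating from $\tau_*$, $-\tau_*$ or $0$, according as $k>0$, $k<0$ or $k=0$. The inverse has norm $O(1/n)$ for $k\ne0$, and at most $\tau_*$ for $k=0$. The mean of $\sin(\xi+U)$ vanishes when $U=U_0$. So $U\mapsto-\beta\mathcal D^{-2}\sin(\xi+U)$ contracts the ball of radius $n^{-1/2}$ for the norm $\|U_0\|+n\|U-U_0\|$. Its fixed point does not depend on $R$, is holomorphic in $I$, and satisfies $U,\mathcal DU=O(1/n)$.

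For $|\im\Th|\le n\tau_*$ we thus obtain a solution germ, defined near the point of the segment where $\Th+It+\varphi$ is real. It depends holomorphically on $(\Th,I)$ and is real for real data. By Cauchy's estimates the area density in these coordinates is $1+O(\tau_*/n)$. Replace $I$ by the integral of this density with respect to $I$. The coordinates are then symplectic, and $\theta,\dot\theta$ differ from $\Th+It,I$ by $O(\tau_*^2/n)$.

\emph{Step 2: one period.} Put $\Th_+=\Th+It_*$ and $\kappa=\pi\beta J_n(a)$. Assume $\im\Th_+\le Y/2$ and $\kappa|e^{i\Th_+}|\le R$. We claim that
\begin{equation}\label{kick}
I'=I+i\kappa e^{i\Th_+}+O(n^{-1/3}),\qquad\Th_+'=\Th_++2\pi I'+O(n^{-1/3}).
\end{equation}
Let $t_1$ be the point of the segment where $\Th+It_1+\varphi(t_1)$ is real, and let $L=\im\varphi(t_1)$. Either $L\le Y-n$, or else $|t_1-t_*|\le C$ and $L\le Y+\frac12\log n+C$.

In the rectangle $|\re t|\le\pi$, $|\im t|\le\tau_*$, the function $\im\varphi$ increases with $\im t$. Go from $t_1$ to $t_1+2\pi$ along the level curve $\im\varphi=L$, following the top edge where that curve leaves the rectangle. This path $\gamma$ is monotone on each half and has bounded length. Put $e_\pm(t)=e^{\pm i(\varphi(t)+\Th+It_1)}$, and let $\gamma_0$ be the part of $\gamma$ within $d=n^{-2/5}$ of $t_*$.

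Off $\gamma_0$ we have $|e_\pm|=1$, $|\varphi'|\ge cn\min(1,|t-t_*|)$ and $|\varphi''|\le Cn$. Integrating by parts, the integral of $e_\pm$ over any subarc there is $O(n^{-3/5})$. On $\gamma_0$ we have $|e_-|\le1$. On the top edge $|e_+|\le C\sqrt n\,e^{-cn|t-t_*|^2}$, so $\int_{\gamma_0}|e_+|\le C$. By Cauchy's theorem
\[
\int_\gamma e_+\,dt=2\pi J_n(a)e^{i(\Th+It_1)}.
\]
With $\vartheta=\theta-\Th-It_1$, equation \eqref{theta} reads $\ddot\vartheta=\frac{i\beta}2(e^{i\vartheta}e_+-e^{-i\vartheta}e_-)$. As long as $\vartheta$ and $\dot\vartheta$ are bounded, integration by parts shows that $\dot\vartheta$ changes by $O(n^{-3/5})$ before and after $\gamma_0$. On $\gamma_0$ we have $\theta=\Th_++O(d)$, so $\dot\vartheta$ jumps by $i\kappa e^{i\Th_+}+O(d)$. If $\gamma_0$ is empty, then $\kappa e^{i\Th_+}=O(n^{-1/2})$. These estimates keep $\vartheta$ and $\dot\vartheta$ bounded, so the solution exists along $\gamma$. Reading its endpoint in the coordinates of Step 1 gives \eqref{kick}. The path depends continuously on the data, so $F$ is single-valued and holomorphic.

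\emph{Step 3: Fourier coefficients.} Write $I'-I=\sum f_k(I)e^{ik\Th_+}$ and $\Th_+'-\Th_+-2\pi I'=\sum g_k(I)e^{ik\Th_+}$. By \eqref{kick}, for $k\ge0$ the numbers $f_k-i\kappa\mathbf 1_{k=1}$ and $g_k$ are $O(n^{-1/3}(\kappa/R)^k)$.

The map is real in $(\Th,I)$. Hence $f_{-k}(I)=\overline{f_k(\bar I)}e^{-2k\tau_*I}$, and the same relation holds for the coefficients $g_k-t_*f_k$. The map is also exact, which gives $f_0=-\sum_kik\,g_kf_{-k}=O(n^C\kappa^2)$. So $g_0$ is real up to a negligible term, and $2\pi I+g_0(I)=2\pi(I-I_0)(1+o(1))+O(n^C\kappa^2)$ for some real $I_0=O(n^{-1/3})$.

Take $\Th_++\pi$ and $2\pi(I-I_0)$ as the final coordinates, and note that $h^2=4\pi\kappa$. Where $\varrho\le h^{1/2}$, the factor $e^{-2\tau_*I}$ above is $1+o(1)$. Elsewhere the negative modes are negligible. Since $R$ was arbitrary, the proposition follows.
\end{proof}

In the variables $(\Th,I/h)$, the map $F$ is therefore a step of size $h$ for the pendulum $\ddot\Th=\sin\Th$, up to a relative error $o(1)$. It has a saddle near the origin with multiplier $e^{1/\lambda}$, where $\lambda\sim1/h$. Parametrize the upper unstable separatrix as $\Gamma(s)$, real for real $s$, with $F\Gamma(s)=\Gamma(s+1)$.

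\subsection{Splitting of the separatrices}

\begin{prop}\label{p.split}
Near $\Th=\pi$, let $\Xi$ be a real-analytic defining function of the stable separatrix that converges to a regular defining function for the limiting pendulum. For a suitable real origin of $s$,
\[
\Xi(\Gamma(s))=-m(\sin2\pi s+o(1))
\]
on bounded complex sets. Here $m>0$, and $m=O(h^N)$ for every $N$.
\end{prop}

\begin{proof}
Let $\Th_0(t)=4\arctan e^{ht}$, which is singular at $t_0=-i\pi/2h$ and at $\bar t_0$. Use coordinates $(t,\zeta)$ given by $\Th=\Th_0(t)$ and $I=\zeta\dot\Th_0(t)$. Fix a large $B$. Let $\mathcal U$ be the half-plane $\re t>-3/h$, taken modulo $2\pi i/h$, with the two sectors
\[
|\im(t-t_0)|\le\re(t-t_0)+B,\qquad|\im(t-\bar t_0)|\le\re(t-\bar t_0)+0.1/h
\]
removed. On $\mathcal U$ we have $\varrho\asymp|\dot\Th_0|\asymp1/\min(|t-t_0|,1/h)$. Put $\epsilon=1/B$. For large $n$ and $|\zeta-1|\le\frac12$, Proposition \ref{p.nf} gives
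\begin{equation}\label{step}
t'=t+\zeta+O(\epsilon),\qquad\zeta'=\zeta+(\ddot\Th_0/\dot\Th_0)(1-\zeta^2)+O(\epsilon\varrho).
\end{equation}
So the energy $\dot\Th_0^2(\zeta^2-1)$ changes by $O(\epsilon\varrho^3)$ in one step.

\emph{Step 1: graphs.} Over $\re t<-2/h$ the unstable separatrix is a graph $\zeta^u=1+o(1)$, and $ds/dt=1+o(1)$ there. We extend this graph to the right, in steps of $\frac14$ in $\re t$, keeping $\zeta^u=1+O(\epsilon)$. For a new point $t'\in\mathcal U$, the disc $|t-t'+1|\le\frac12$ lies in the known region. By Rouch\'e's theorem it contains a unique preimage of $t'$. Along the backward orbit $\sum\varrho^3\le C\varrho(t')^2$, so the energy estimate gives $\zeta^u(t')=1+O(\epsilon)$ with a uniform constant. Thus $\zeta^u$ is defined on all of $\mathcal U$. In the same way the stable separatrix is a graph $\zeta^s=1+O(\epsilon)$ over the mirror image of $\mathcal U$ in the imaginary axis.

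Consider the segment from $t_0+2iB$ to $\bar t_0-0.2i/h$. It and the backward orbits of its points stay at distance at least $c/\varrho$ from the sectors. Write the dynamics on the unstable graph as $t\mapsto t+z(t)$. Cauchy's estimates give $z'=O(\epsilon\varrho)$ and $z''=O(\epsilon\varrho^2)$ there. Hence $z\,ds/dt$ changes by a factor $1+O(\epsilon\varrho^2)$ in each step, and $ds/dt=1+O(\epsilon)$. So in the $s$-plane the segment becomes a nearly vertical curve $\mathcal L$. It runs from height $-b$ to height $b'$, with $b\asymp1/h$ and $b'\ge0.8b$. Put the origin of $s$ on $\mathcal L$.

\emph{Step 2: a periodic function.} Regard $d=\zeta^u-\zeta^s$ as a function of $s$ near $\mathcal L$. By the invariance of both graphs and \eqref{step}, $d(s+1)=e^{\phi(s)}d(s)$ with $\phi$ holomorphic and $\phi=O(\varrho)$. For $s$ between $\mathcal L$ and $\mathcal L+1$ put
\[
\psi(s)=\frac1{2i}\int_{\mathcal L}\phi(\sigma)\cot\pi(\sigma-s)\,d\sigma .
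\]
With the appropriate orientation of $\mathcal L$, the continuation of $\psi$ solves $\psi(s+1)-\psi(s)=\phi(s)$. Away from the ends of $\mathcal L$ it satisfies $\psi'=O(\varrho)$. Subtract a constant so that $\psi$ vanishes at the point $s_b\in\mathcal L$ of height $-b+2$. Then $e^{\pm\psi}$ grows at most polynomially with the distance from $s_b$, and $\hat d=de^{-\psi}$ is $1$-periodic. Expand
\[
\hat d=\sum_kc_ke^{2\pi ik(s-s_b)} .
\]
Integrating near the two ends of $\mathcal L$ gives $|c_k|\le C$ for $k\ge0$, and $|c_k|\le b^Ce^{-2\pi|k|(b+b'-4)}$ for $k<0$.

\emph{Step 3: $c_1$ is bounded away from zero.} Pass to any subsequence and take $t_0$ as the origin of $t$. In the variable $u=i\Th+\log(h^2/2)$, Proposition \ref{p.nf} shows that $F$ converges to the semistandard map. Along a further subsequence $\zeta^u,\zeta^s,s-s_b$ and $\psi$ converge as well.

The limit of $\zeta^u$ is an invariant graph with $\zeta=1+O(\epsilon)$, and so is the curve given by $u^-$ in Theorem \ref{t.semi}. By \eqref{step}, their difference is multiplied by $1+(2+O(\epsilon))/t$ in each step. The product of these factors over an infinite past is zero, so the two graphs coincide. Likewise the limit of $\zeta^s$ is given by $u^+$.

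Theorem \ref{t.semi} now shows that the limit of $\hat d$ has modulus $e^{-2\pi y(1+o(1))}$ at $t=iy$, as $y\to\infty$. At that point $\im(s-s_b)=y(1+O(\epsilon))+O(1)$. The limit has no modes with $k<0$, so its first non-zero mode is $k=1$. Hence $|c_1|\ge c>0$ for large $n$.

\emph{Step 4: the real axis.} For bounded $s$, the mode $k=1$ has size comparable to $e^{-2\pi b}$. The modes with $|k|\ge2$ contribute $O(e^{-3\pi b})$, which is negligible. On bounded sets, $\Xi\circ\Gamma$ equals $\hat d$ times a factor that is constant up to $1+o(1)$. So, after normalization, its subsequential limits are non-zero real trigonometric polynomials of degree at most one.

Close up the real separatrices to a loop by a vertical segment near $\Th=\pi$. By exactness the signed area between this loop and its image is zero. Up to a quadratic error, this area is the integral of the difference of the two graphs over a fundamental interval. So each limit has mean zero and is a sinusoid. Finally, the bounds on $c_{\pm1}$ give $m=O(e^{-c/h})$.
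\end{proof}

\subsection{The return map}

\begin{proof}[Proof of Theorem \ref{t.std}]
Work in the real scaled coordinates. Let $\gamma^u(\xi)$ and $\gamma^s(\eta)$ be the linearizing parametrizations at the saddle $O$, with $\xi>0$ and $\eta>0$ on the upper separatrices. Use $\gamma^u(\xi)+\gamma^s(\eta)-O$ as a chart on a fixed polydisc. Let $J(\xi,\eta)$ be the area density, normalized by $J(0,0)=1$, and replace $(\xi,\eta)$ by $(\xi J(0,\eta),\eta J(\xi,0))$. The density is then $1$ on both axes, and $F$ is linear on both axes. Area preservation gives
\[
F(\xi,\eta)=\bigl(e^{1/\lambda}\xi(1+O(E)),\ e^{-1/\lambda}\eta(1+O(E))\bigr),\qquad E=\xi\eta .
\]
Near a fixed point $(\xi_0,0)$ of the chart use coordinates $(s,E)$, with $s=\lambda\log\xi+\mathrm{const}$. Near a fixed point $(0,\eta_0)$ use $(\tilde s,\tilde E)=(-\lambda\log\eta,\xi\eta)$. In both systems $F$ acts as $(s,E)\mapsto(s+1+O(\lambda E),E+O(E^2))$, and the area form is the same constant multiple of $(1+O(E))\,ds\wedge dE$.

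An iterate of $F$ of order $O(1/h)$ follows the separatrix from the first neighbourhood to the second. It is holomorphic for $|s|\le c\lambda$ and $|E|\le c$, with $\tilde s=O(\lambda)$ and $\tilde E=O(1)$. On $E=0$ write it as $\tilde s=s+\chi(s)$, $\tilde E=M(s)$. By Proposition \ref{p.split} we may assume $M(s)=-m(\sin2\pi s+o(1))$.

The iterate commutes with $F$, so $\chi(s+1)-\chi(s)=O(\lambda m)$ on bounded sets. Also $\chi^{(j)}=O(h^{j-1})$ by Cauchy's estimates. Newton's formula, which expresses $\chi'$ through finite differences, then gives $\chi'=O(h^N)$ for every $N$. By area preservation $\partial_E\tilde E=1+O(h^N)$ on $E=0$. Hence for $E=O(\lambda m)$,
\[
\tilde s=s+\chi(0)+o(1),\qquad\tilde E=E-m\sin2\pi s+o(m).
\]
Now let $E$ be near a positive value $E_0\asymp\lambda m$. Then $j=O(\lambda\log(1/E_0))$ further iterates near the saddle bring the orbit back to the first neighbourhood, with
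\[
s'=s+\lambda\log\tilde E+j+c_n+o(1),\qquad E'=\tilde E+o(m).
\]
Here $c_n$ is a real constant, and we used that $m$ is smaller than any power of $h$.

Choose the integer $j$ and $E_0=(1+o(1))2\pi\lambda m/K$ so that $\lambda\log E_0+j+c_n=0$. This is possible because changing $j$ by one changes $E_0$ by a factor $e^{1/\lambda}\to1$. In the coordinates $u=2\pi s$ and $v=2\pi\lambda(E-E_0)/E_0$ we obtain
\[
v'=v-K\sin u+o(1),\qquad u'=u+v'+o(1).
\]
These estimates are uniform on bounded complex sets, so they hold with all derivatives. The Jacobian of the chart is asymptotically constant, and the orbits stay in the annulus of Proposition \ref{p.nf}. Hence $S_K\in\cR$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
By Theorems \ref{t.std} and \ref{t.univ}, $\cR$ contains every composition of time-one maps of compactly supported Hamiltonians. An embedding of the disc that preserves area and orientation extends to a compactly supported Hamiltonian diffeomorphism, and the latter is a limit of such compositions. This proves Theorem B.

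In particular $G_0\in\cR$. So for every large $n$ there is a map $Q_n^{-1}f^{k_n}Q_n$, with $Q_n$ of constant Jacobian, to which Corollary \ref{c.open} applies. Thus $f$ has a bounded invariant set of positive area with a positive exponent, whose orbits make $n+o(1)$ turns per period. Let $\Sigma_n$ be an ergodic component of positive area in this set. On compact sets, $f^{k_n}$ depends continuously in $C^\infty$ on the forcing in $L^1$. So Corollary \ref{c.open} still applies after a small change of the forcing, and Theorem A follows.
\end{proof}

\end{document}
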